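# The ranks of all higher Gaussian maps of a general curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k\ge 3$, the $k$-th Gaussian map of the canonical bundle of a general complex curve of genus $g\ge2$ has maximal rank. It is surjective if and only if $g\ge (k+1)(k+4)$.

## 1. Introduction

Let $C$ be a smooth complex projective curve of genus $g\ge2$. Its $k$-th Gaussian map [W] is
$$\gamma^k:H^0\big(C\times C,\;K_C\boxtimes K_C(-k\Delta)\big)\to H^0\big(C,(k+2)K_C\big).$$
Let $I_k$ be the space of symmetric ($k$ even) or alternating ($k$ odd) tensors in the source. Tensors of the other parity automatically vanish to order $k+1$ along $\Delta$. So $\gamma^k$ has the same image as its restriction
$$\mu_k:I_k\to H^0\big((k+2)K_C\big),\qquad \ker\mu_k=I_{k+2}.$$
Put
$$\chi_m=\tfrac12(g-1)\big(g-(m-1)(m+2)\big)+\tfrac12\big(1+(-1)^m\big).$$
Then $\dim I_0=\chi_0$, $\dim I_1=\chi_1$ and $\chi_k-\chi_{k+2}=h^0((k+2)K_C)$. Hence $\dim I_m\ge\chi_m$, and equality forces $\mu_{m-2}$ to be surjective.

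**Previous results.** Let $C$ be general.

* The map $\mu_1$ has maximal rank except for $g=9,11$, where the rank drops by one (Ciliberto–Harris–Miranda [CHM], Ciliberto–Miranda [CM]).
* The map $\mu_2$ is injective for $g\le17$ and surjective for $g\ge18$. This is due to Calabri, Ciliberto and Miranda [CCM], who asked for the ranks of the higher maps.
* For $k\ge3$, the main known result (see the account in [L]) is that of Ríos Ortiz [RO, Theorem D]: $\gamma^k$ is surjective for $g>4(k+2)^2+2$. The arXiv version of [RO] also states a criterion for curves on K3 surfaces in the range $g-1>\frac94(k+2)^2$. Faro, Frediani and Lacopo [FFL] gave other proofs of surjectivity for certain large genera.

We answer the question of [CCM] for all $k$ and $g$.

**Theorem A.** *For a general curve of genus $g\ge2$ and every $m\ge5$, we have $\dim I_m=\max(0,\chi_m)$.*

**Theorem B.** *Let $k\ge3$ and let $C$ be general of genus $g\ge2$. If $g\ge(k+1)(k+4)$, then $\gamma^k$ is surjective. If $g<(k+1)(k+4)$, then $\mu_k$ is injective and not surjective.*

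For example, $\gamma^3$ is surjective exactly for $g\ge28$, whereas [RO, Theorem D] requires $g\ge103$.

Theorem B follows from Theorem A with $m=k+2$. Only non-surjectivity needs comment. In that range $\chi_{k+2}<0$, so $\dim I_k=\max(0,\chi_k)<h^0((k+2)K_C)$. For $k=3,4$ the value of $\dim I_k$ comes from the results quoted above. The two exceptional values, $\dim I_3=1,6$ for $g=9,11$, are also too small.

**Method.** We degenerate $C$ to a cycle of $g-1$ elliptic curves. As in the tropical independence method of Jensen and Payne [JP], each product of two differentials is assigned to the place where its valuation is smallest. A limit of elements of $I_m$ then gives a Laurent polynomial at each node, and each elliptic curve imposes a linear relation between its two polynomials. Sections 2 and 3 compute this relation, and Section 4 studies its iterates. Sections 5–7 carry out the degeneration.

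**Notation.** Fix $m\ge5$ and put
$$\epsilon=(-1)^m,\quad r=\lfloor m/2\rfloor,\quad h=\lceil m/2\rceil,\quad \kappa=rh,\quad M=2\kappa+h-1=\tfrac12(m-1)(m+2).$$
Let $P^+_\alpha$ and $P^-_\alpha$ be the spaces of even and odd functions $f(y)=\sum_{|n|\le\alpha}f_ne^{ny}$. With $X=2\cosh y$, these are polynomials in $X$, and $\sinh y$ times polynomials in $X$, respectively.

Let $\Phi(\beta)\subset P_\beta^\epsilon$ consist of the $\phi$ vanishing to order at least $m$ at $y=0$. Let $\Phi_0(\beta)\subset\Phi(\beta)$ be defined by $\phi_0=0$. For $\beta\ge r$ we have $\dim\Phi_0(\beta)=\beta-r$.

We use two classical facts [PS, Part V]. Zeros are counted with multiplicity.

* **(Z1)** A nonzero function $\sum p_n(y)e^{ny}$, with $p_n$ nonzero polynomials, has fewer than $\sum(1+\deg p_n)$ real zeros.
* **(Z2)** A nonzero polynomial with $n$ terms has fewer than $n$ positive zeros.

## 2. A linear relation attached to an elliptic curve

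Let $E=\mathbb C/(2\pi i\mathbb Z+\mathbb Z\log Q)$ with $0<|Q|<1$, marked at $p=-\tau/2$ and $q=\tau/2$.

We say that $E$ is *general* if $(Q,\tau)$ avoids a countable union of proper analytic subsets. In particular $\tau$ is not torsion. A *fixed* object is one chosen before $E$. Our assertions concern ranks of matrices with meromorphic entries. A lower bound for such a rank may therefore be checked for one real $\tau>0$ and $Q\to0^+$.

Put
$$\theta(z)=\sum_{s\ge0}2c_s\sinh\big((s+\tfrac12)z\big),\qquad c_s=(-1)^sQ^{\binom{s+1}2}c_0,$$
where $c_0=1+O(Q)$ is chosen so that $\theta'(0)=1$. Then $\theta(z+\log Q)=-Q^{-1/2}e^{-z}\theta(z)$. Define
$$\zeta=\frac{\theta'}{\theta},\qquad \mathsf k(x,w)=\frac{\theta(x+w)}{\theta(x)\theta(w)},\qquad u(z)=\frac{\theta(z-q)}{\theta(z-p)},\qquad \omega=\frac{u'}u .$$
On $E\times E$ put $\delta=z_1-z_2$, $e^y=u(z_1)/u(z_2)$ and $\eta_x=\zeta(z_1-x)-\zeta(z_2-x)$. For $n\ne0$, the following are meromorphic functions on $E\times E$:
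$$S_n=e^{ny}\mathsf k(\delta,n\tau),\qquad \Omega=e^{-y}\big(e^y\mathsf k(\delta,\tfrac\tau2)-\mathsf k(\delta,-\tfrac\tau2)\big)^2,$$
$$L_n=e^{ny}\mathsf k(z_1-p,n\tau)\,\mathsf k(z_2-p,-n\tau),\qquad R_n=e^{ny}\mathsf k(z_1-q,n\tau)\,\mathsf k(z_2-q,-n\tau).$$
Comparing poles gives the classical identities
$$R_n=S_n\big(\zeta(\delta+n\tau)-\zeta(n\tau)-\eta_q\big),\qquad S_1+S_{-1}=2\zeta(\delta)-\eta_p-\eta_q. \tag{1}$$
The first also holds with $L_n,\eta_p$ in place of $R_n,\eta_q$.

Let $O_\alpha$ be the space of $\epsilon$-symmetric functions in the span of $1$, the $S_n$ with $0<|n|\le\alpha$, and $\eta_q-\eta_p=\omega(z_1)-\omega(z_2)$. Comparing poles again, $S_1-S_{-1}-\omega(z_1)-\omega(z_2)$ is constant, and $\Omega-\omega(z_1)\omega(z_2)$ is a combination of $1$ and $\omega(z_1)+\omega(z_2)$.

**Definition.** Let $\alpha\ge1$ and $\phi,\phi'\in P_\alpha^\epsilon$. We write $\phi\to\phi'$, an *arrow of size $\alpha$*, if $\phi_0=\phi'_0$ and some function
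$$F=\phi_0\Omega+\sum_{n\ne0}(\phi_nL_n+\phi'_nR_n)+F_0,\qquad F_0\in O_\alpha, \tag{2}$$
vanishes to order at least $m$ along $\Delta$.

This relation is linear. It is also symmetric, because the involution $\iota(z_1,z_2)=(-z_2,-z_1)$ fixes $y$ and $\delta$, exchanges $\eta_p$ with $\eta_q$, and exchanges $L_n$ with $R_n$.

For $f=\sum f_ne^{ny}$ put
$$\hat f(y,\delta)=\sum f_ne^{ny}\theta(\delta+n\tau),\qquad \bar f(y)=\hat f(y,0).$$
For $\phi\in P^\epsilon_\alpha$ put
$$\psi=(X-2)\phi,\qquad G_\phi=\theta(\delta)\Big(\phi_0\Omega+\sum_{n\ne0}\phi_n(L_n+R_n)\Big).$$
By (1),
$$L_n+R_n=S_n\big(2\zeta(\delta+n\tau)-2\zeta(n\tau)-2\zeta(\delta)+S_1+S_{-1}\big).$$
So $G_\phi$ is a function of $(y,\delta)$, and it satisfies
$$G_\phi(y+\tau,\delta+\log Q)=-Q^{-1/2}e^{-\delta}G_\phi(y,\delta). \tag{3}$$
Its poles in $\delta$ are simple and lie on the lattice, and its residue at $\delta=0$ is $\psi$. Thus
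$$H_\phi=G_\phi-\frac{\psi(y)}{2\sinh(\delta/2)}$$
is holomorphic for $|\operatorname{Re}\delta|<-\log|Q|$. We write $\operatorname{mult}$ for the multiplicity at $(y,\delta)=(0,0)$.

**Lemma 1.** *Let $\beta\le\alpha$ and $\phi,\phi'\in P^\epsilon_\beta$. Then $\phi\to\phi'$ with size $\alpha$ if and only if $\phi,\phi'\in\Phi(\beta)$ and there are $a\in P_\alpha^\epsilon$, $b\in P_\beta^{-\epsilon}$ such that $\bar b=\phi'-\phi$ and*
$$\operatorname{mult}\hat b\ge m,\qquad \operatorname{mult}\big(H_\phi+\hat a+\partial_\delta\hat b\big)\ge m+1. \tag{4}$$

*Proof.* By (1), the functions (2) are exactly those given by
$$\theta(\delta)F=G_\phi+\hat a+\partial_\delta\hat b-\eta_q\hat b,\qquad \bar b=\phi'-\phi .$$
For odd $m$, the coefficient $b_0$ accounts for the element $\eta_q-\eta_p$ of $O_\alpha$.

Near a general point of $\Delta$ we have $y=\omega(z_2)\delta+O(\delta^2)$, and $\omega$ is not constant. So the order along $\Delta$ of a series $\sum_{j\ge-1}c_{ij}y^i\delta^j$ is the least $i+j$ with $c_{ij}\ne0$.

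Now $F-\iota^*F=-(\eta_q-\eta_p)\hat b/\theta(\delta)$ has order $\operatorname{mult}\hat b$, so the first inequality in (4) is necessary. When it holds, $\eta_q\hat b$ has order at least $m+1$ and can be dropped. The terms $y^i\delta^{-1}$ then give the condition $\phi\in\Phi(\beta)$, and the remaining terms give the second inequality. Finally $\bar b\in\Phi(\beta)$, so $\phi'\in\Phi(\beta)$. ∎

Given $\alpha\ge\beta$, put
$$\mathcal S=\{\phi\in\Phi(\beta):\phi\to\phi\},\qquad \mathcal K=\{\bar b:\ b\in P^{-\epsilon}_\beta,\ \operatorname{mult}\hat b\ge m\}\subset\Phi_0(\beta).$$
For $\bar b\in\mathcal K$, the function $-(\eta_q-\eta_p)\hat b/\theta(\delta)$ gives an arrow $-\bar b\to\bar b$. By linearity and symmetry,
$$\phi\to\phi'\iff \phi'-\phi\in\mathcal K\ \text{ and }\ \phi'+\phi\in\mathcal S. \tag{5}$$

## 3. The limit $Q\to0$

Put $\tau_s=(s+\frac12)\tau$ and $X_s=2\cosh\tau_s$. Let
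$$\Pi=\prod_{s=0}^{r-1}(X-X_s)^{m-1-2s},$$
which has degree $\kappa$ in $X$.

**Lemma 2.** *Conditions (4) are equivalent to linear equations, indexed by $i,s\ge0$,*
$$B_{i,s}(b)=0\quad(i+2s\le m-2),\qquad A_{i,s}(a,b)+C_{i,s}(\phi)=0\quad(i+2s\le m-1).$$
*For fixed $\tau>0$ and $Q\to0$, these linear forms satisfy*
$$B_{i,s}(b)\to b^{(i)}(\tau_s),\qquad A_{i,s}(a,b)\to a^{(i)}(\tau_s)+(s+\tfrac12)b^{(i)}(\tau_s),$$
$$C_{i,s}(\phi)=\sum_{\ell=1}^{s-1}(-1)^{s-\ell+1}Q^{-\binom{s-\ell+1}2}\big(1+O(Q)\big)\,\psi^{(i)}(\ell\tau)+O(\|\phi\|). \tag{6}$$
*There are $\kappa$ equations $B$ and $\kappa+h$ equations $A$.*

*Proof.* Let $(H,n)$ be $(\hat b,m)$ or $(H_\phi+\hat a+\partial_\delta\hat b,\ m+1)$. Then $H(-y,-\delta)=(-1)^nH(y,\delta)$, and $H$ has a Fourier expansion in odd powers of $e^{\delta/2}$. Let $H_s(y)$ be the coefficient of $e^{(s+1/2)\delta}$. By parity, $\operatorname{mult}H\ge n$ means
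$$\sum_{s\ge0}(s+\tfrac12)^jH_s^{(i)}(0)=0\qquad\text{for } i+j\le n-2,\quad i+j\equiv n \pmod 2 .$$
Choose $j_0\in\{0,1\}$ with $j_0\equiv n-i\pmod 2$. Let $p_{i,s}(x)$ be the scalar multiple of $x^{j_0}\prod_{0\le l<s}(x^2-(l+\frac12)^2)$ that equals $1$ at $s+\frac12$. The conditions are equivalent to the vanishing of
$$c_s^{-1}\sum_{s'\ge s}p_{i,s}(s'+\tfrac12)\,H_{s'}^{(i)}(0),\qquad i+2s\le n-2. \tag{7}$$
Applied to $\hat b$, $\hat a+\partial_\delta\hat b$ and $H_\phi$, formula (7) defines $B$, $A$ and $C$. The coefficients of $\hat f$ are $c_sf(y+\tau_s)$, which gives the first two limits.

Now take $H=H_\phi$. The coefficient of $e^{(s+1/2)\delta}$ in $G_\phi$ is $H_s$ in the strip $0<\operatorname{Re}\delta<-\log Q$. In the strip $\log Q<\operatorname{Re}\delta<0$ it is $H_s-\psi$. So (3) gives $H_s(y)=-Q^s(H_{s-1}-\psi)(y+\tau)$ for $s\ge1$. Hence
$$H_s(y)=(-1)^sQ^{\binom{s+1}2}\Big(H_0(y+s\tau)+\sum_{\ell=1}^s(-1)^{s-\ell+1}Q^{-\binom{s-\ell+1}2}\psi(y+\ell\tau)\Big).$$
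The function $H_0$ is a Laurent polynomial in $e^y$ of bounded degree. Its coefficients are $O(\|\phi\|)$, because $G_\phi$ converges on the line $\operatorname{Re}\delta=1$ as $Q\to0$. Substituting into (7) gives (6). ∎

We say that $(\alpha,\beta)=(\lceil\nu/2\rceil,\lfloor\nu/2\rfloor)$ has *level $\nu$*.

**Lemma 3.** *At level $M$, the map $(A,B):P_\alpha^\epsilon\times P_\beta^{-\epsilon}\to\mathbb C^{M+1}$ is bijective in the limit $Q\to0$. Moreover, for general $E$:*

1. *At level at most $M$, if $\phi\in\Phi(\beta)$ and $0\to\phi$ or $\phi\to0$, then $\phi=0$.*
2. *If $\alpha<\kappa+h$, the only function (2) giving an arrow $0\to0$ is $F=0$.*
3. *At level $M+1$, every $\phi\in\Phi(\beta)$ has an arrow to some $\phi'\in\Phi(\beta)$, and $\mathcal K\cap\mathcal S$ is a line.*

*Proof.* The source has dimension $\alpha+\beta+1=M+1$. Let $(a,b)$ be in the kernel of the limit map. Then $\Pi$ divides $b$, and hence also $a$. The function $(a+yb/\tau)/\Pi$ vanishes at the $2h$ points $\pm\tau_0,\dots,\pm\tau_{h-1}$. It is a combination of $2(\alpha+\beta-2\kappa+1)=2h$ functions $e^{ny}$ and $ye^{ny}$. By (Z1) it is zero, so $a=b=0$. This proves bijectivity and part 1.

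For part 2, $\bar b=0$ makes $b$ constant, and $\operatorname{mult}\hat b\ge m$ then gives $b=0$. The limit equations make $a$ divisible by $\prod_{s<h}(X-X_s)^{m-2s}$, which has degree $\kappa+h$. So $a\mapsto A(a,0)$ is injective.

At level $M+1$, the map $(A,B)$ is onto with a one-dimensional kernel. By part 2, this kernel maps isomorphically onto $\{\phi':0\to\phi'\}=\mathcal K\cap\mathcal S$. ∎

**Lemma 4.** *Let $Y$ be a fixed finite-dimensional space of Laurent polynomials in $e^y$. Let $n_\ell\ge0$, for $\ell\ge1$, have finite sum. For small $\tau>0$, the map $f\mapsto(f^{(i)}(\ell\tau))_{i<n_\ell}$ has maximal rank on $Y$.*

*Proof.* We may assume $\dim Y=\sum n_\ell$. Choose a basis with distinct vanishing orders at $0$ and put $y=\tau x$. After rescaling, the basis tends to distinct monomials in $x$ as $\tau\to0$. Apply (Z2). ∎

Put $n_*=\sum_{\ell=1}^{r-1}(m-1-2\ell)$.

**Lemma 5.** *Let $\beta>\kappa$.*

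1. *For general $E$, $\dim\mathcal K=\dim P^{-\epsilon}_{\beta-\kappa}$, and $\mathcal K$ meets any fixed subspace of dimension at most $n_*$ trivially.*
2. *If $m$ is odd or $\beta\ge\kappa+2$, the spaces $\mathcal K$ for general $E$ together span $\Phi_0(\beta)$.*
3. *If $m=6$ and $\beta=10$, they span a subspace of codimension at most one in $\Phi_0(10)$.*

*Proof.* By Hermite interpolation in $X$, the limit equations $B$ are independent. Therefore $\mathcal K$ tends to
$$\mathcal K_0=\{\,b(y+\tfrac\tau2)-b(y-\tfrac\tau2):\ b\in\Pi\cdot P^{-\epsilon}_{\beta-\kappa}\}.$$
Elements of $\mathcal K_0$ vanish at $\ell\tau$ to order at least $m-1-2\ell$. Lemma 4 now gives part 1.

Let $\mu\ne0$ be a functional on $\Phi_0(\beta)$ that kills all general $\mathcal K$, and hence all $\mathcal K_0$. By (Z1), the Taylor coefficients $[y^n]$ with $m\le n<2\beta$ and $n\equiv m\pmod2$ form a basis of $\Phi_0(\beta)^*$. Let $n$ be the largest index occurring in $\mu$. Put
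$$\pi(x)=\prod_{s<r}\big(x^2-(s+\tfrac12)^2\big)^{m-1-2s},\qquad \nabla f(x)=f(x+\tfrac12)-f(x-\tfrac12).$$
Take $b=\Pi(X-2)^l$ or $b=\Pi(X-2)^l\sinh y$, according to parity. Put $y=\tau x$ and let $\tau\to0$. The term $[y^n]$ dominates $\mu$, and we obtain
$$[x^n]\,\nabla(\pi x^j)=0\qquad\text{for }0\le j\le2(\beta-\kappa),\quad j\equiv m-1 \pmod 2. \tag{8}$$
This forces $n<2\kappa-1$, since otherwise $j=n+1-2\kappa$ violates (8).

Let $j_0\in\{0,1\}$ be the least admissible $j$, and put $f=\pi x^{j_0}$ and $w=x^2$. Then
$$f(x+\tfrac12)=x^{m-1}P(w)J(x),\qquad P(w)=\prod_{\ell=1}^{r-1}(w-\ell^2)^{m-1-2\ell},$$
where $J$ is monic, nonconstant, and has only negative real roots. Write $J=J_0(w)+xJ_1(w)$. By parity,
$$\nabla f=2x^mPJ_1,\qquad \nabla\big((x^2-\tfrac14)f\big)=2x^mP\,(J_0+wJ_1).$$
Under the hypothesis of part 2, (8) applies to both polynomials. To reach a contradiction, it suffices to show that all coefficients of
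$$T(w)=P\cdot\big(J_0+(w+\sqrt{-1})J_1\big),$$
up to its degree, are nonzero.

For $\operatorname{Im}w>0$ we have $J_0J_1\ne0$ and $0\le\arg(J_0/J_1)\le\arg w$. Indeed, this holds for $J=x+c$ with $c>0$. Multiplying $J$ by $x+c$ replaces $z=J_0/J_1$ by $(cz+w)/(z+c)$, which preserves the condition. It follows that all zeros of $T$ lie in the closed lower half-plane.

The leading coefficient of $T$ is real and $T(0)$ is not. So $T(0)\ne0$, and the centroid of the zeros lies in the open lower half-plane. Hence $\operatorname{Im}(T'/T)(0)<0$, and so $T'(0)\ne0$. By Gauss–Lucas, the zeros of $T'$ lie in the closed lower half-plane, and they have the same centroid. Iterating proves part 2.

For $m=6$ we have $P=(w-1)^3(w-4)$ and $J=(x+\frac12)(x+1)^2(x+2)^2(x+3)$. This gives
$$2PJ_1=19w^6-582w^4+1300w^3-693w^2-300w+256 .$$
By (8), every nonzero $\mu$ has top index $n=16$. So the annihilator has dimension at most one. ∎

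**Lemma 6.** *At level $M+1$, let $Y\subset\Phi(\beta)$ be a fixed subspace with $\dim Y\ge n_*-1$. Then $Y+\mathcal S=\Phi(\beta)$ for general $E$.*

*Proof.* It suffices to show that $(a,\phi)\mapsto A(a,0)+C(\phi)$ maps $P_\alpha^\epsilon\times Y$ onto $\mathbb C^{\kappa+h}$.

The values $\psi^{(i)}(\ell\tau)$ occurring in (6) are those with $\ell\ge1$ and $i+2\ell\le m-3$. There are at most $n_*-1$ of them. By Lemma 4, for small $\tau$ they can be prescribed arbitrarily with $\phi\in Y$.

For $0\le i\le m-5$, choose $\phi\in Y$ with $\psi^{(i)}(\tau)=1$ and all the other values zero. Put $s_i=\lfloor(m-1-i)/2\rfloor\ge2$. By (6), $Q^{\binom{s_i}2}C(\phi)$ tends, up to sign, to the coordinate vector with index $(i,s_i)$.

The other $\kappa+h-(m-4)$ coordinates of $A(a,0)$ tend to Hermite interpolation conditions at the points $X_s$. Since $m\ge5$, their number is at most $\alpha=\kappa+\lceil h/2\rceil$. So they are independent on $P^\epsilon_\alpha$, and the map is onto for small $Q$. ∎

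## 4. Chains

A *chain of level $\nu$ and length $n$* is a sequence $\phi^0\to\phi^1\to\dots\to\phi^n$ in $\Phi(\beta)$ with arrows of size $\alpha$, where $(\alpha,\beta)$ has level $\nu$. The $j$-th arrow is taken on a curve $E_j$, and $E_1,\dots,E_n$ are chosen general, one after another.

**Proposition 7.** *Let $m\ne6$. At level $M-1$, let $W\subset\Phi(\beta)$ be a fixed subspace. Every chain of length at least $\dim W$ that starts in $W$ is zero.*

*Proof.* By Lemma 3(1), a chain is determined by its first term, and also by its last term. So it suffices to show that a fixed $\phi\ne0$ has no arrow to $\Phi(\beta)$ for general $E$. Each new curve then lowers the dimension of the space of chains, until it is zero.

Suppose instead that $\phi$ has such an arrow for general $E$. Take a general small $\tau>0$, so that $\psi(\tau)\ne0$. Multiply the equations of Lemma 2 and their solution by $(-1)^hQ^{\binom{h-1}2}$, and let $Q\to0$. The rescaled solutions converge, because the limit of $(A,B)$ is injective. Since $h\ge3$, formula (6) shows that the limit $(a,b)$ satisfies $\Pi\mid b$ and, for $i+2s\le m-1$,
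$$a^{(i)}(\tau_s)+(s+\tfrac12)b^{(i)}(\tau_s)=\begin{cases}0&\text{if } s<h-1,\\ \psi^{(i)}(\tau)&\text{if } s=h-1.\end{cases} \tag{9}$$
Put $D=a+yb/\tau$. It vanishes at $\pm\tau_s$ to order at least $m-2s$ for $s<h-1$, and $D(\tau_{h-1})=\psi(\tau)\ne0$.

*Odd $m$.* Here $\Pi$ divides $a$. The function $D/\Pi$ has $2h-2$ real zeros and is a combination of $2h-2$ functions $e^{ny}$ and $ye^{ny}$. This contradicts (Z1).

*Even $m=2r$.* Since $b(\tau_{r-1})=0$, equation (9) gives
$$\frac{D'(\tau_{r-1})}{D(\tau_{r-1})}=\frac{\psi'(\tau)}{\psi(\tau)}. \tag{10}$$
Write $D=\frac{\Pi}{X-X_{r-1}}(\tilde a+y\tilde b)$, where $\tilde a,\tilde b$ are Laurent polynomials in $e^y$ and $X-X_{r-1}$ divides $\tilde b$. Normalize $(\tilde a,\tilde b)$ to have norm one, and pass to a limit along a sequence $\tau\to0$.

The limit $D_0=\tilde a_0+y\tilde b_0$ is nonzero and even, and it vanishes at $0$ to order at least $2r-2$. Both $\tilde a_0$ and $\tilde b_0$ are divisible by $X-2$. The quotient $D_0/(X-2)$ is a combination of $2r-2$ functions $e^{ny}$ and $ye^{ny}$. By (Z1) and parity, $D_0$ therefore has order exactly $2r-2$.

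Thus the normalized $D$ is $\prod_{s\le r-2}(y^2-\tau_s^2)^{2r-2s}$ times a factor that converges near $0$ to a nonvanishing function. Multiplying (10) by $\tau$ and passing to the limit gives
$$\sum_{s=0}^{r-2}(2r-2s)\Big(\frac1{r-1-s}+\frac1{r+s}\Big)=\operatorname{ord}_0\psi .$$
For $r\ge4$, Bertrand's postulate gives a prime $\ell$ with $r<\ell<2r-2$. It divides exactly one denominator on the left. It does not divide the corresponding numerator $2(2r-\ell)$. So the left side is not an integer, a contradiction. ∎

**Proposition 8.** *Let $m\neq6$. At level $M+1$, every chain of length $n\le\dim\Phi_0(\beta)$ with $\phi^0=\phi^n=0$ is zero.*

*Proof.* All terms of the chain lie in $\Phi_0=\Phi_0(\beta)$. Let $\Sigma$ be the span of the lines $\mathcal K\cap\mathcal S$ for general $E$. By Lemma 5(1), $\dim\Sigma\ge n_*+1$.

Let $U\subset\Phi_0$ be a fixed subspace not containing $\Sigma$. Let $U'\subset\Phi_0$ be the space of targets of arrows starting in $U$. For general $E$ we have $U\cap\mathcal K\cap\mathcal S=0$. By (5) and Lemma 3(3),
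$$\dim U'=\dim U+1,\qquad\text{and}\qquad \phi\in U,\ \phi\to0\ \Longrightarrow\ \phi=0. \tag{11}$$

*Claim: if $\operatorname{codim}U\ge2$, then $U'\not\supset\Sigma$ for general $E$.*

Suppose $U'\supset\Sigma$ for general $E$. Enlarging $U$, we may assume $\operatorname{codim}U=2$. Then $Y=U\cap\Sigma$ has dimension at least $n_*-1$, so $Y+\mathcal S=\Phi(\beta)$ by Lemma 6.

Given $\xi\in\mathcal K$, choose $\phi\in Y$ with $\xi+2\phi\in\mathcal S$. By (5), $\phi\to\phi+\xi$, so $\phi+\xi\in U'$. Since $\phi\in\Sigma\subset U'$, we get $\xi\in U'$. Thus $\mathcal K\subset U'$.

Every element of $U$ differs from an element of $U'$ by an element of $\mathcal K$, so $U\subset U'$. Hence $U'=U+\Sigma$. This hyperplane is independent of $E$ and contains every general $\mathcal K$. That contradicts Lemma 5(2), which applies because $\beta=\kappa+\lfloor h/2\rfloor$ and $m\ne6$. The claim is proved.

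Put $U_0=0$ and $U_j=U_{j-1}'$, formed on $E_j$. By the claim and (11), $\dim U_j=j$ and $U_j\not\supset\Sigma$ for $j<\dim\Phi_0$. We have $\phi^j\in U_j$. Starting from $\phi^n=0$, (11) gives successively $\phi^{n-1}=\dots=\phi^1=0$. ∎

## 5. Degeneration to a cycle

If $g\le m$ then $I_m=0$, because a general point of $C$ is not a Weierstrass point. So assume $N:=g-1\ge m$.

Consider the cycle graph with vertex set $\mathbb Z/N$ and positive rational edge lengths. A *$d$-arc* is a path $I=[i,i+d]$ with $0\le d\le N$. Its complement is $I^c=[i+d,i+N]$. Its *centre* is a vertex if $d$ is even and an edge if $d$ is odd. If its edges have lengths $t_1,\dots,t_d$ in order, put
$$w(I)=\sum_{l=1}^d\min(l,d+1-l)\,t_l .$$
We always choose the lengths so that $w(I)\ne w(I^c)$ for all $I$. Call $I$ *short* if $w(I)<w(I^c)$. Subarcs of short arcs are short.

A *pattern* is a set of arcs that contains all $0$-arcs and is closed under taking subarcs. Let $\alpha_j$ and $\beta_e$ be the numbers of its arcs centred at the vertex $j$ and at the edge $e$. Then $\beta_e\le\alpha_j$ whenever $j$ is an end of $e$. The pattern of all $d$-arcs with $d<\nu$ has level $\nu$ everywhere.

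Attach a general marked elliptic curve $E_j$ to each vertex. For a pattern $\mathcal P$, let $Z(\mathcal P)$ be the vector space of collections $(\phi^e,F_j)$ with the following properties:

* $\phi^e\in\Phi(\beta_e)$ for each edge $e$;
* $F_j$ is a function (2) on $E_j\times E_j$ giving an arrow $\phi^{(j-1,j)}\to\phi^{(j,j+1)}$ of size $\alpha_j$.

All the $\phi^e$ have the same constant coefficient. Let $Z_0(\mathcal P)$ be the subspace where it vanishes.

**Proposition 9.** *If $\mathcal P$ is the pattern of short arcs, then $\dim I_m\le\dim Z(\mathcal P)$ for a general curve of genus $g$.*

*Proof.* **The family.** On the universal cover of the cycle, let $V_i$ be the piecewise linear function that vanishes at $i$ and has outward slope $l$ on the $l$-th edge from $i$, in both directions. The minimum over all lifts of $i$ defines a function $v_i$ on the cycle, with exactly one concave corner. Rescale so that all edge lengths are integers and all corners are at integer points.

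Join $q\in E_j$ to $p\in E_{j+1}$ by a chain of $t_e-1$ smooth rational curves, where $t_e$ is the length of the edge $(j,j+1)$. Let $\mathcal X\to\operatorname{Spec}\mathbb C[[t]]$ be a smoothing with regular total space. Its generic fibre has genus $N+1=g$. The components $Y$ of the central fibre correspond to the integer points of the cycle.

**A basis of differentials.** For $n\ge0$, let $\sigma_n$ and $\sigma_{-n}$ be the forms on $E$, unique up to scalars, with divisors at least $nq-(n+1)p$ and $np-(n+1)q$. Thus $\sigma_0=dz$. The forms $\sigma_n$ ($n\in\mathbb Z$) and $\omega\,dz$ are linearly independent.

Consider the line bundle $\omega_{\mathcal X/\mathbb C[[t]]}(-\sum v_i(Y)Y)$. On each component other than the corner of $v_i$, it has exactly one section up to scalars, and this section does not vanish at the nodes. On $E_{i\pm n}$, before the corner is reached, the section is $\sigma_{\pm n}$.

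On the corner component the degree is $N+2$ if it is elliptic and $N+1$ if it is rational. In both cases, the sections of the central fibre supported on that component form a space of dimension $N$. The sections that extend to $\mathcal X$ form a space of dimension $N+1$. So one of them is nonzero on some other component, and hence on all the others.

We obtain a relative differential $s_i$ whose order along $Y$ is at least $v_i(Y)$, with equality away from the corner. Choose also $s_\infty$ restricting to $(\omega+\text{const})\,dz$ on each $E_j$. The $s_i$ and $s_\infty$ form a basis, as one sees on the central fibre.

**Limits of products.** For $i\le i'$ in the cover, $V_i+V_{i'}$ has minimum $w([i,i'])$, attained exactly on the centre. This minimum strictly increases with the interval. So if $I=[i,i']$ is short, then $v_i+v_{i'}$ attains its minimum $w(I)$ exactly on the centre of $I$, and neither corner lies there. Thus $t^{-w(I)}s_i\otimes s_{i'}$ has a limit on every $E_j\times E_j$, and this limit is zero unless $j$ lies in the centre.

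Comparing divisors shows that, for $n\ge1$ and up to nonzero scalars,
$$\sigma_n\otimes\sigma_{-n}=S_{n+1}-S_n,\qquad \sigma_{n-1}\otimes\sigma_{-n}=R_n,\qquad \sigma_n\otimes\sigma_{1-n}=L_n ,$$
where we omit $dz_1dz_2$. The $\epsilon$-symmetrized rescaled products therefore have the following limits.

* A $2n$-arc centred at $j$ gives an element of $O_{n+1}\subset O_{\alpha_j}$ on $E_j$.
* A $(2n-1)$-arc centred at $(j,j+1)$ gives $c(R_n+\epsilon R_{-n})$ on $E_j$ and $c'(L_n+\epsilon L_{-n})$ on $E_{j+1}$. Here $c$ and $c'$ are the double residues of the quadratic differential $t^{-w(I)}s_is_{i'}$ at the two ends of the rational chain, so $c=c'$.
* The product of $s_\infty$ and $s_j$ gives an element of $O_1$ on $E_j$.
* For even $m$, $s_\infty\otimes s_\infty$ gives an element of $\Omega+O_1$ on every $E_j$.

These limits are linearly independent, because on each $E_j$ they are products of distinct pairs of independent forms.

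The rescaled products span a lattice in the space of $\epsilon$-symmetric tensors of the generic fibre. Intersect this lattice with $I_m$ and reduce modulo $t$. The result has dimension $\dim I_m$. Its elements have the form (2) on each $E_j\times E_j$ and vanish to order at least $m$ along the diagonal. So it embeds in $Z(\mathcal P)$. Semicontinuity completes the proof. ∎

**Lemma 10.** *Let $d_0=\lceil N/2\rceil-1$ and $0\le c\le(d_0+1)/2$. The edge lengths can be chosen so that:*

* *all $d$-arcs with $d<d_0$ are short;*
* *exactly $c$ of the $d_0$-arcs are not short, and they are consecutive;*
* *if $N$ is even, the short $N/2$-arcs are $N/2$ consecutive ones.*

*Proof.* Give one edge $e_0$ length $1+x$ with $x>0$, and give the others length $1$. A $d$-arc with $d\le N/2$ that avoids $e_0$ is short. One that has $e_0$ as its $l$-th edge is short exactly when
$$x<\frac{\Gamma_d}{\min(l,d+1-l)},\qquad \Gamma_d=\Big\lfloor\frac{(N-d+1)^2}4\Big\rfloor-\Big\lfloor\frac{(d+1)^2}4\Big\rfloor .$$
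For $d=N/2$ this threshold is $0$. For $d=d_0$ the $c$ smallest thresholds belong to consecutive arcs and are at most $4\Gamma_{d_0}/(d_0+1)$. For $d<d_0$ we have $\Gamma_d\ge2\Gamma_{d_0}$, so the thresholds are at least $4\Gamma_{d_0}/d_0$.

Perturb the other lengths slightly to separate equal thresholds. Then take $x$ just above the $c$-th threshold for $d_0$, or just below the first if $c=0$. ∎

## 6. Proof of Theorem A for $m\ne6$

The critical genus is $(m-1)(m+2)=2M$.

**The case $g<2M$.** Apply Lemma 10 with $c=0$. Since $N\le2M-2$, all $\alpha_j$ and $\beta_e$ are at most their values at level $M$. On at least $\lfloor N/2\rfloor-1$ consecutive vertices and their adjacent edges, they are at most their values at level $d_0+1\le M-1$.

On those edges $\beta_e\le(N+1)/4$, so $\dim\Phi(\beta_e)\le\lfloor N/2\rfloor-1$. By Proposition 7, the corresponding $\phi^e$ vanish. By Lemma 3(1) and (2), all $\phi^e$ and $F_j$ vanish. Proposition 9 gives $I_m=0$.

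**The case $g\ge2M$.** The pattern $\mathcal P$ of short arcs has $\binom{N+1}2$ elements. Removing a maximal arc from a pattern imposes at most one linear condition on $Z$. So it suffices to find edge lengths and a pattern $\mathcal P'\subset\mathcal P$ with
$$|\mathcal P'|=NM,\qquad Z_0(\mathcal P')=0. \tag{12}$$
Indeed, Proposition 9 then gives
$$\dim I_m\le\binom{N+1}2-NM+\frac{1+\epsilon}2=\chi_m .$$

Put $c=\lfloor M/2\rfloor-r$. Start with all $d$-arcs with $d<M$. Remove $c$ consecutive $(M-1)$-arcs, and add $c$ consecutive $M$-arcs that contain none of the removed ones. Call the result $\mathcal P'$.

If $N=2M-1$, Lemma 10 with this $c$ realizes such a $\mathcal P'$ as the pattern of short arcs. If $N\ge2M$, Lemma 10 with $c=0$ gives a pattern containing such a $\mathcal P'$.

The pattern $\mathcal P'$ has level $M$ outside two blocks with disjoint vertex sets. The first block is a chain of level $M-1$. The second is a chain of level $M+1$, whose two end edges have $\beta_e=\lfloor M/2\rfloor$. Their lengths are:

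| | level $M-1$ | level $M+1$ |
|---|---|---|
| $M$ even | $c-1$ | $c$ |
| $M$ odd | $c$ | $c+1$ |

In each case the length equals $\dim\Phi_0(\beta)$ for that level.

Take an element of $Z_0(\mathcal P')$. By Proposition 7, its $\phi^e$ vanish on the first block. By Lemma 3(1), the vanishing propagates in both directions to the two end edges of the second block. By Proposition 8, the $\phi^e$ vanish on that block too. By Lemma 3(2), all $F_j$ vanish. This proves (12). ∎

## 7. The case $m=6$

Here $\kappa=9$, $h=3$, $M=20$ and $n_*=4$. Two statements replace Propositions 7 and 8.

**(a)** *Consider $n$ successive arrows in $\Phi(9)$ on general curves, all of size at most $10$ and at least one of size at most $9$. If the sequence starts in a fixed subspace of dimension at most $n+1$, it is zero.*

For $\beta=9$ we have $\mathcal K=0$, since $\Pi$ divides no nonzero element of $P_9^-$. So the sequence is constant, and its value lies in every $\mathcal S$.

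In (9) we now have $b=0$, and $a$ is a scalar multiple of $(X-X_0)^6(X-X_1)^4$. If a fixed $\phi\neq0$ lies in $\mathcal S$ for general $E$, then (10) determines $\psi'/\psi$, and hence $\phi$ up to a scalar. So each arrow of size $10$ lowers the dimension of any fixed subspace of dimension at least two. After $n-1$ of the arrows, a subspace $W$ of dimension at most two remains.

For size $9$, equation (9) forces $a=0$. If $W\cap\mathcal S\ne0$ for general $E$, a limit of unit vectors as $Q\to0$ gives a nonzero $\phi\in W$ with $\psi(\tau)=\psi'(\tau)=0$. For small $\tau$ this contradicts Lemma 4. This proves (a).

**(b)** *Write $\mathcal K_\beta$ for $\mathcal K\subset\Phi_0(\beta)$. For six general curves,*
$$\Phi_0(11)=\mathcal K_{11}(E_1)\oplus\mathcal K_{11}(E_2)\oplus\bigoplus_{j=3}^6\mathcal K_{10}(E_j).$$

The left side has dimension $8$. By Lemma 5(1), the first two summands have dimension two and meet trivially, and the others are lines. By Lemma 5(3), the span $\Sigma$ of all general $\mathcal K_{10}$ has codimension at most two in $\Phi_0(11)$. By Lemma 5(2), $\mathcal K_{11}(E_1)+\mathcal K_{11}(E_2)+\Sigma=\Phi_0(11)$. So each of the four general lines raises the dimension by one. This proves (b).

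**The case $g<40$.** Apply Lemma 10 with $c=0$ if $N\le36$, and with $c=1$ if $N=37$ or $38$. There are six consecutive vertices with $\alpha_j\le10$, one of them with $\alpha_j\le9$, whose adjacent edges all have $\beta_e\le9$. Elsewhere $\alpha_j,\beta_e\le10$, apart from at most one vertex with $\alpha_j=11$.

Since $\dim\Phi(9)=7$, statement (a) shows that $\phi^e=0$ on those edges. Lemma 3(1), used in both directions, and Lemma 3(2) give $Z(\mathcal P)=0$. So $I_6=0$.

**The case $g\ge40$.** Let $\mathcal P'$ have $\alpha_j=\beta_e=10$ except on two separate blocks:

* six consecutive edges have $\beta_e=9$, and one vertex between them has $\alpha_j=9$;
* six consecutive vertices have $\alpha_j=11$, and one edge between them has $\beta_e=11$.

Then $|\mathcal P'|=20N$. Take an element of $Z_0(\mathcal P')$. Since $\dim\Phi_0(9)=6$, statement (a) shows that its $\phi^e$ vanish on the first block. The vanishing propagates to both ends of the second block. The six successive differences across that block then sum to zero, so they all vanish by (5) and (b). With Lemma 3(2), this proves (12).

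It remains to choose lengths for which such a $\mathcal P'$ consists of short arcs. Lemma 10 does this with $c=0$ for $N\ge42$, and with $c=1$ for $N=40,41$.

For $N=39$, label the edges by $\mathbb Z/39$. Give the edges $-15,0,1,16$ length $9$ and all others length $1$. These lengths are symmetric under $z\mapsto1-z$. For the $19$-arc centred at the edge $z$, we have $w(I)-w(I^c)=8f(z)-10$, where $f(1),\dots,f(20)$ are
$$6,4,2,0,-1,-1,0,0,0,-1,-2,-2,-2,-2,-1,-1,-3,-5,-7,-8 .$$
So the $19$-arcs that are not short are the six centred at $-2,\dots,3$.

An $18$-arc that is not short must lie in two of these. For the centres $\frac12,\frac32,\frac52$, the differences $w(I)-w(I^c)$ are $1,-7,-23$. So exactly one $18$-arc is not short, and consequently all arcs with fewer edges are short. Taking complements, the short arcs form exactly a pattern $\mathcal P'$ as above.

This completes the proof of Theorem A. ∎
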